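\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\Mt}{\mathcal{M}^{\mathrm{tight}}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\sh}{\operatorname{sh}}
\title{\textbf{Typical distances in high-genus hyperbolic surfaces with many cusps}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We consider a Weil--Petersson random hyperbolic surface whose number of cusps $n$ is proportional to its genus $g$. We prove that two uniform points are at distance $\log(g)/\delta(n/g)+O(1)$ in probability, where $\delta(n/g)\in(0,1)$ is given explicitly in terms of Bessel functions. This is the counterpart of a theorem of Lions \cite{Lions} on triangulations, in the regime of hyperbolic surfaces put forward by Budzinski, Chapuy and Louf \cite{BCL}, and its error term is optimal. The proof counts geodesic arcs between cusps by means of the tight volumes of Budd and Zonneveld \cite{BZ}, and shows that most of the arcs counted are shortest paths.
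\end{abstract}

\section{Introduction}

\paragraph{High genus random geometry.}
The Weil--Petersson measure is the most studied model of random hyperbolic surfaces. Mirzakhani \cite{Mir13} showed that a closed surface of large genus $g$ sampled from it has diameter of order $\log(g)$. Such a surface looks locally like the hyperbolic plane and its spectral gap is nearly optimal \cite{AM}. By the argument of \cite{GK}, this forces typical distances to be $(1+o(1))\log(g)$. The gap stays nearly optimal with $n=o(\sqrt g)$ cusps \cite{Huang,HHMTWZ}, and it collapses for $\sqrt g\ll n\ll g$ \cite{SW}. At the other extreme, in genus $0$, distances are of order $n^{1/4}$ and the scaling limit is the Brownian sphere \cite{BC}.

When $n$ is proportional to $g$, a typical point sees cusps at bounded distance, and comparison with the hyperbolic plane no longer predicts the answer. The discrete version of this regime is that of uniform triangulations with genus proportional to their size. Budzinski and Louf \cite{BLo} found their local limit. Budzinski, Chapuy and Louf \cite{BCL} proved that their distances are logarithmic. They also raised the corresponding problem for Weil--Petersson surfaces with $n$ proportional to $g$. Lions \cite{Lions} then obtained the first-order asymptotics of typical distances in triangulations. For surfaces, asymptotics of the volumes for all cusp densities were obtained in \cite{WLQ}, and Budd and Lions \cite{BLi} described short tight geodesics for a random number $n\gg g^3$ of cusps. In this paper we determine typical distances up to an additive constant when $n$ is proportional to $g$. To our knowledge, even the first-order constant was not known.

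\paragraph{Main theorem.}
Let $X_{g,n}$ be a Weil--Petersson random surface of genus $g$ with $n$ labelled cusps, and let $d$ be its distance. We write $H_i$ for the horoball around the $i$-th cusp whose boundary has length $1$.

Let $J_0,J_1$ be the Bessel functions and $j_0$ the first positive zero of $J_0$. For $0\le\rho<j_0/(2\pi)$, set
\begin{equation}\label{defeta}
\mu=\frac{\rho J_1(2\pi\rho)}{2\pi},\qquad
\eta(u)=\int_0^1J_0\Big(2\pi\sqrt{\rho^2+u^2(1-t^2)}\Big)\,dt .
\end{equation}
The parameter $\mu$ increases from $0$ to $\mu_c=j_0J_1(j_0)/(4\pi^2)$, and we regard all quantities as functions of $\mu$. Let $z$ be the first positive zero of $\eta$, and put
\[
A=\int_0^zu^2\eta(u)\,du,\qquad \Phi=\frac{2\mu z}{A}.
\]
We will see that $\Phi$ is an increasing bijection from $(0,\mu_c)$ to $(0,\infty)$. We define
\[
\delta(\alpha)=2z\big(\Phi^{-1}(\alpha)\big)\in(0,1).
\]

\begin{theorem}\label{main}
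Fix $\alpha\in(0,\infty)$ and let $n=n_g$ satisfy $n/g\to\alpha$. Given $X_{g,n}$, let $x^1,x^2$ be independent points sampled from the normalized area. There are $c,C>0$ depending only on $\alpha$ such that, for every $s\ge0$,
\[
\limsup_{g\to\infty}\ \PP\bigg(\Big|d(x^1,x^2)-\frac{\log(g)}{\delta(n/g)}\Big|\ge s\bigg)\le Ce^{-cs}.
\]
In particular, $d(x^1,x^2)/\log(g)\to1/\delta(\alpha)$ in probability. Both statements also hold for $d(H_1,H_2)$.
\end{theorem}

The fluctuations do not vanish in the limit (see the end of Section~\ref{secfinal}), so the error term has the right order. The number $\delta(\alpha)$ is also the growth rate of balls at every scale up to the typical distance.

\begin{theorem}\label{growth}
In the same setting, let $r_g\to\infty$ with $r_g\le\log(g)/\delta(n/g)$. Then
\[
\frac1{r_g}\log\#\{i:d(x^1,H_i)\le r_g\}\xrightarrow[g\to\infty]{(\PP)}\delta(\alpha).
\]
\end{theorem}

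As $\alpha\to0$, the exponent $\delta(\alpha)$ tends to $1$, the growth rate of the hyperbolic plane. As $\alpha\to\infty$, expanding \eqref{defeta} near $\mu_c$ gives $\delta(\alpha)\sim\pi^{-1}(3\sqrt5\,j_0)^{1/2}\alpha^{-1/4}$. Here the exponent $1/4$ is the Brownian one, and the prefactor is the constant that normalizes the length spectrum in \cite{BLi}. Our proof does not cover $n/g\to0$ or $n/g\to\infty$, and it does not identify a limit law.

\paragraph{Strategy of the proof.}
The proof in \cite{Lions} explores a ball layer by layer, using the Markov property of uniform triangulations and a local limit theorem near a boundary. The boundary of a ball in a hyperbolic surface is not geodesic, so its complement is not a Weil--Petersson surface. We count shortest paths instead.
\begin{itemize}
\item \textbf{Tight curves.} Cusps create many geodesics that follow almost the same route. To remove this redundancy, we keep only \emph{tight} curves, which cannot be shortened even by sliding over cusps. This notion comes from \cite{BGM} for maps and from \cite{BZ,BLi} for surfaces. A path of length $r$ between two cusps gives a tight curve of length at most $2r+2$ around them. The expected number of such curves is of order $e^{\delta r}/g$, which gives the lower bound on distances.
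\item \textbf{Lassos.} A lasso is a tight curve that bounds a pair of pants with two cusps. The main step is to show that the arc joining these cusps inside the pair of pants is a shortest path in the whole surface, except with probability $O(e^{\delta r}/g)$. A shortcut determines another pair of pants with tight boundaries, and a crossing argument shows that few values of the twist along the lasso can make use of it. A second moment bound then produces a positive proportion of pairs of cusps within distance $\log(g)/\delta$. Only simple multicurves are ever counted.
\item \textbf{Isoperimetric inequalities.} As in \cite{BCL,Lions}, the last step needs no sharp constant. We show that a bounded neighbourhood of any set of positive density covers most of the surface.
\end{itemize}

\paragraph{Structure of the paper.}
Section~\ref{secprel} collects definitions and the results we quote. Section~\ref{secfinal} deduces the two theorems from three estimates. Section~\ref{secvol} studies tight volumes. The first two estimates are proved in Section~\ref{seclasso} and the third in Section~\ref{seciso}.

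\tableofcontents

\section{Preliminaries}\label{secprel}

\subsection{Definitions}\label{secdef}
We write $X=X_{g,n}$ and $\chi=2g-2+n$. Area is denoted by $|\cdot|$, so that $|X|=2\pi\chi$, and length by $\ell(\cdot)$. The open $s$-neighbourhood of a set $U$ is $B(U,s)$. The constants $c,C>0$ may change from line to line. Outside Section~\ref{secvol}, they depend only on $\alpha$. We write $a\asymp b$ if $cb\le a\le Cb$.

Let $\MM_{h,k}(\bL)$ be the moduli space of hyperbolic surfaces of genus $h$ with $k$ labelled geodesic boundaries of lengths $\bL$. A boundary of length $0$ is a cusp. Its Weil--Petersson volume $V_{h,k}(\bL)$ is a polynomial with nonnegative coefficients. We use the conventions $V_{0,3}=1$ and $V_{1,1}(L)=(L^2+4\pi^2)/48$, and we set $V_{h,k}=V_{h,k}(\mathbf 0)$ and $|\bL|=\sum L_i$.

We use Mirzakhani's integration formula \cite{Mir07} in the following form. Consider surfaces equipped with an ordered geodesic multicurve of a given topological type. Cutting along the multicurve sends the Weil--Petersson measure to the product of $\prod x_i\,dx_i$, where the $x_i$ are the lengths of the curves, and of the Weil--Petersson measures of the pieces. This holds up to a symmetry factor, at most $1$, which depends only on the type. The factors $x_i$ come from the twists, which are uniform.

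The \emph{thin regions} of $X$ are the horoballs $H_i$ and, for each simple closed geodesic $\gamma$ with $\ell(\gamma)<1$, the collar bounded by the two equidistant curves of length $1$. This collar has width at most $2\log(2/\ell(\gamma))$. The other points are \emph{thick}. By the collar theorems \cite[Chapter~4]{Buser}, thin regions are embedded and at distance at least $1$ from each other, and the injectivity radius at thick points is bounded below. The thin regions have total area at most $3\chi<|X|/2$. The points at distance at least $s>0$ from the thick part have area at most $3\chi e^{-s}$.

\begin{lemma}\label{pants}
Let $P$ be the pair of pants with two cusps and a boundary $\gamma$ of length $\ell\ge4$. There are antipodal points $t_1,t_2\in\gamma$ such that, for $a\in\{1,2\}$ and $u\in\gamma$,
\[
d_\gamma(t_a,u)\le d_P(H_a,u)\le d_\gamma(t_a,u)+1 .
\]
Moreover, $d_P(H_1,H_2)=2\log(2\cosh(\ell/4))\le\ell/2+1$.
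\end{lemma}
\begin{proof}
The surface $P$ is the double of a convex quadrilateral with two ideal vertices and a base of length $\ell/2$, with right angles at its ends $t_1,t_2$. By folding, the distances can be computed in this quadrilateral. Place it in the upper half-plane with the first cusp at $\infty$, with $t_1=i$, and with the base on the unit circle. The second cusp is then at $b=\coth(\ell/4)$, and $\partial H_1$ is at height $2b$. The point of the base at distance $\sigma$ from $t_1$ has height $1/\cosh\sigma$, so its distance to $H_1$ is $\log(2b\cosh\sigma)\in[\sigma,\sigma+1]$. The axis of symmetry meets the side joining the cusps at height $\sqrt{b^2-1}$, which gives the last formula.
\end{proof}

\subsection{Tight boundaries}
Let $Y$ be a surface of genus $h$ with $k\ge1$ distinguished boundaries, some of which may be cusps, where $2h-2+k\ge1$. Suppose that $Y$ has $p$ further cusps, called \emph{free}. Let $\overline Y$ be the topological surface obtained by filling in the free cusps. A boundary of positive length is \emph{tight} if it is the unique shortest closed curve of $Y$ in its free homotopy class in $\overline Y$. Distinguished cusps count as tight. Let $\Mt_{h,k,p}(\bL)$ be the set of such surfaces whose $k$ distinguished boundaries are tight. Define
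\[
T_{h,k}(\bL)=\sum_{p\ge0}\frac{\mu^p}{p!}\operatorname{Vol}\Mt_{h,k,p}(\bL),\qquad
F_{h,k}=\sum_{p\ge0}\frac{\mu^p}{p!}V_{h,k+p}.
\]
Thus $T_{h,k}(\mathbf 0)=F_{h,k}$ and $\partial_\mu F_{h,k}=F_{h,k+1}$. The second formula also defines $F_{0,1}$ and $F_{0,2}$, with $V_{0,1}=V_{0,2}=0$.

Consider a simple multicurve of $\overline Y$ whose components are not homotopic to a point, to a distinguished boundary, or to each other. By \cite{FHS}, the shortest representatives in $Y$ of its components are disjoint simple closed geodesics; see \cite[Proposition~3.1]{BLi}. We call their lengths the \emph{tight lengths} of the multicurve. For almost every $Y$, distinct interior simple closed geodesics have distinct lengths, so these representatives are unique. If $Y$ has tight boundaries, cutting along them therefore gives pieces with tight boundaries. We apply Mirzakhani's formula to each distribution of the free cusps among the pieces. For $f\ge0$, this gives
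\begin{equation}\label{integ}
\int_{\Mt_{h,k,p}(\bL)}\sum_\Gamma f(\text{tight lengths of }\Gamma)\,dY
\le p!\,[\mu^p]\int f(\mathbf x)\prod_vT_v(\bL,\mathbf x)\prod_ix_i\,dx_i .
\end{equation}
Here $\Gamma$ runs over the isotopy classes of ordered multicurves of a given type in $\overline Y$, and $T_v$ is the tight volume associated with the piece $v$.

The next lemma goes back to Morse \cite{Morse}. In a cover of $\overline Y$, paths are understood to avoid the lifts of the free cusps, and their lengths are measured in $Y$.

\begin{lemma}\label{morse}
Let $\gamma$ be a tight boundary of length $\ell>0$, and let $\widetilde\gamma$ be a lift of $\gamma$ to the universal cover of $\overline Y$. Any path between two points of $\widetilde\gamma$ is at least as long as the segment of $\widetilde\gamma$ between them.
\end{lemma}
\begin{proof}
A shorter path, extended along $\widetilde\gamma$, gives a closed curve with some winding number $k\ge1$ and length less than $k\ell$ in the annular cover associated with $\gamma$. After a small perturbation, this curve splits into finitely many simple loops. These have winding numbers $0$ or $\pm1$, so at least $k$ of them project to curves homotopic to $\gamma$. Each of those has length at least $\ell$, a contradiction.
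\end{proof}

\subsection{Recursions for the volumes}
Put $R=\rho^2/2$ and $M_j=\partial_R^j\big(J_0(2\pi\sqrt{2R})\big)$. Then $d\mu/dR=M_0$, and Taylor's formula in \eqref{defeta} gives $\eta(u)=\sum_jM_ju^{2j}/(2j+1)!!$. This is the series called $\eta$ in \cite{BZ}. Define $a_i$ and $[\bd]_h$ by
\[
\frac1{\eta(u)}=\sum_{i\ge0}a_iu^{2i},\qquad
T_{h,k}(\bL)=\sum_{\bd\in\mathbb Z_{\ge0}^k}[\bd]_h\prod_{i=1}^k\frac{L_i^{2d_i}}{(2d_i+1)!}.
\]
Budd and Zonneveld prove that the tight volumes obey a topological recursion \cite[Theorem~3]{BZ}. In terms of coefficients, it reads as follows. We have $T_{0,3}=a_0$ and $T_{1,1}(L)=a_1/8+a_0L^2/48$. In all other cases, with $D=(d_2,\dots,d_k)$,
\begin{equation}\label{rec}
[d_1,D]_h=\sum_{i\ge0}a_i\,S(d_1+i),
\end{equation}
where
\begin{align*}
S(m)={}&\sum_{j=2}^k(2d_j+1)\,[m+d_j-1,D\setminus d_j]_h\\
&+\frac12\sum_{b+b'=m-2}\bigg([b,b',D]_{h-1}+\sum_{\substack{h_1+h_2=h\\I\sqcup J=\{2,\dots,k\}}}[b,D_I]_{h_1}[b',D_J]_{h_2}\bigg).
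\end{align*}
Brackets with a negative entry or genus, or with genus $0$ and at most two entries, are zero. We also need the dilaton equation \cite[Corollary~5]{BZ}:
\begin{equation}\label{dil}
(2h-2+k)F_{h,k}=\sum_{j\ge0}\frac{M_j}{(2j+3)!!}\,[j+1,0^k]_h .
\end{equation}

Finally, we quote two facts from \cite{MZ}. The first is part of their Theorem~1.2:
\begin{equation}\label{mz}
V_{h,1}\asymp(2h-2)!\,(4\pi^2)^{2h}h^{-1/2}\qquad(h\ge1).
\end{equation}
The second is their identity (Ia). With all $d_i=0$, its left side is at most $V_{h,p+2}$, so
\[
V_{h-1,p+4}+6\sum_{\substack{h_1+h_2=h\\I\sqcup J=\{1,\dots,p\}}}V_{h_1,|I|+2}V_{h_2,|J|+2}\le V_{h,p+2}.
\]
Summing over $p$ with weight $\mu^p/p!$ gives, for $h\ge2$,
\begin{equation}\label{kdv}
F_{h-1,4}+\sum_{h_1=1}^{h-1}F_{h_1,2}F_{h-h_1,2}\le F_{h,2}.
\end{equation}

\section{From pairs of cusps to typical points}\label{secfinal}
From now on we write $\delta=\delta(n/g)$ and $r_*=\log(g)/\delta$. The two theorems follow from the next three statements, which are proved in Sections~\ref{seclasso} and~\ref{seciso}.

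\begin{proposition}\label{few}
For $g$ large and all $s\ge0$, we have $\PP(d(H_1,H_2)\le s)\le Ce^{\delta s}/g$.
\end{proposition}

\begin{theorem}\label{many}
Let $r=r(g)$ be integers with $r\to\infty$ and $r\le r_*$. With probability at least $1-Ce^{\delta r}/g-o(1)$, there is a simple graph on $\{1,\dots,n\}$ with at least $cge^{\delta r}$ edges and degrees at most $Cr^3e^{\delta r}$, such that $d(H_i,H_j)\le r+1$ for every edge $\{i,j\}$.
\end{theorem}

\begin{proposition}\label{conc}
There is a constant $C_0$ such that the following holds with high probability. For all $t\in(0,1)$ and all measurable $U\subset X$ with $|U|\ge t|X|$,
\[
|B(U,s_t)|\ge(1-t)|X|,\qquad\text{where }s_t=C_0\log(2/t).
\]
\end{proposition}

Let $W_i$ be the part of $H_i$ within distance $1$ of $\partial H_i$. It has area $1-e^{-1}$, and each of its points is within distance $3/2$ of every point of $\partial H_i$. We will also use a simple count. In a graph with $n$ vertices, $N$ edges and maximal degree $\Delta$, the set $\mathcal S$ of vertices of degree at least $N/n$ satisfies
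\begin{equation}\label{degrees}
\#\mathcal S\ge N/\Delta,
\end{equation}
since $2N\le N+\Delta\,\#\mathcal S$.

\begin{proof}[Proof of Theorem~\ref{main}]
We begin with the upper bound. Fix $K\ge1$ and take $r=\lfloor r_*-K\rfloor$. With probability at least $1-Ce^{-\delta K}-o(1)$, the conclusions of Theorem~\ref{many} and Proposition~\ref{conc} both hold. By \eqref{degrees} with $\Delta\le n$, the set $\mathcal S$ has at least $cge^{-\delta K}$ elements, and each of them has at least $cge^{-\delta K}$ neighbours.

Apply Proposition~\ref{conc} with $t=c'e^{-\delta K}$, where $c'$ is small. With conditional probability at least $1-t$, the point $x^1$ lies in $B(W_i,s_t)$ for some $i\in\mathcal S$. Given such an $i$, with probability at least $1-t$ the point $x^2$ lies in $B(W_j,s_t)$ for some neighbour $j$ of $i$. Then $d(x^1,x^2)\le r+4+2s_t$. Hence
\[
\PP\big(d(x^1,x^2)>r_*+CK\big)\le Ce^{-\delta K}+o(1).
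\]

For the lower bound, let $t$ be small. On the event of Proposition~\ref{conc}, each of the two points lies in $\bigcup_iB(W_i,s_t)$ with probability at least $1-t$. Each set $B(W_i,s_t)$ has area at most $Ce^{s_t}$. By Proposition~\ref{few} and the invariance of $X$ under relabelling of the cusps,
\begin{align*}
\PP\big(d(x^1,x^2)\le r_*-s\big)
&\le2t+o(1)+\frac{Ce^{2s_t}}{g^2}\sum_{i,j}\PP\big(d(H_i,H_j)\le r_*-s+2s_t\big)\\
&\le2t+o(1)+Ce^{4s_t-\delta s}.
\end{align*}
For large $s$, we conclude by taking $t=e^{-cs}$ with $c$ small.

Finally, $x^1$ and $x^2$ fall in two distinct sets $W_i,W_j$ with a probability that is bounded below and does not depend on $X$. On this event the pair $(i,j)$ is uniform and independent of $X$, and $|d(x^1,x^2)-d(H_i,H_j)|\le3$. This gives the statement on $d(H_1,H_2)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{growth}]
Let $\mathcal N$ be the number of cusps in the statement. If $x^1\in B(W_i,s_t)$, then $\mathcal N\le\#\{j:d(H_i,H_j)\le r_g+s_t\}$. By Proposition~\ref{few}, the expectation of $\mathcal N$ on the event $x^1\in\bigcup_iB(W_i,s_t)$ is thus at most $C(t)e^{\delta r_g}$. This event has probability at least $1-t-o(1)$ for small $t$, so the upper bound follows from Markov's inequality.

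For the lower bound, apply Theorem~\ref{many} with $r=\lfloor(1-\varepsilon)r_g\rfloor$, so that $e^{\delta r}=o(g)$. By \eqref{degrees}, with high probability $\#\mathcal S\ge cg/r^3$. By Proposition~\ref{conc}, with high probability $x^1$ is within $C\log(r)$ of some $W_i$ with $i\in\mathcal S$. All neighbours of $i$ are then counted in $\mathcal N$, so $\mathcal N\ge ce^{\delta r}$.
\end{proof}

Proposition~\ref{few} and Theorem~\ref{many} also show that $\PP(d(H_1,H_2)\le r_*-s)\asymp e^{-\delta s}$ for every large fixed $s$ and all large $g$. The lower bound passes to $d(x^1,x^2)$ through the sets $W_i$. So no choice of centering makes these distances converge to a constant.

\section{Growth rate of tight volumes}\label{secvol}
We show here that $T_{g,k}(\bL)$ grows exponentially at rate $z$ in each boundary length, and we extract its coefficients. The method is the one used for $\mu=0$ in \cite{Mir13,MZ,MP}. A positive recursion depending on $\mu$ is also the basis of \cite{WLQ}, where much finer asymptotics of $V_{g,n}$ are obtained. We give full proofs of the estimates that we need for tight boundaries.

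Fix $0<\mu_0<\mu_1<\mu_c$. In this section constants depend on $\mu_0$ and $\mu_1$. Unless stated otherwise, estimates are uniform over $\mu\in[0,\mu_1]$.

\subsection{The coefficients of the recursion}

\begin{lemma}\label{zeros}
We have $\eta(u)=M_0\prod_{j\ge1}(1-u^2/z_j^2)$, where $z_1=z\in(0,\frac12]$ and $z_j^2\ge\lfloor j/2\rfloor^2-\frac14$ for $j\ge2$. Moreover $z<\frac12$ if $\mu>0$. The numbers $\beta_i=a_iz^{2i}-a_{i-1}z^{2i-2}$, with $a_{-1}=0$, satisfy $0\le\beta_i\le C2^{-i}$, and $a_i\asymp z^{-2i}$.
\end{lemma}
\begin{proof}
For $\rho=0$ we have $\eta(u)=\sin(2\pi u)/(2\pi u)$. Let $\rho>0$ and $w=\sqrt{u^2+\rho^2}$. The classical identity $\int_0^wJ_0(2\pi\sqrt{w^2-s^2})\,ds=\sin(2\pi w)/(2\pi)$ gives
\[
u\eta(u)=\frac{\sin(2\pi w)}{2\pi}-E(w),\qquad E(w)=\int_0^\rho\frac{J_0(2\pi v)\,v\,dv}{\sqrt{w^2-v^2}}.
\]
The function $E$ is positive and decreasing on $[\rho,\infty)$, and taking $u=0$ shows that $E(\rho)\le1/(2\pi)$. Recall that $\rho<\frac12$. Thus $\eta<0$ at $w=\frac12,1,\frac32,\dots$, while $\eta>0$ at $w=\rho$ and at $w=k+\frac14$ for integers $k\ge1$. This gives a zero with $w\in(\rho,\frac12)$, and a zero in each interval $(k,k+\frac14)$ and $(k+\frac14,k+\frac12)$.

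Now view $\eta$ as an entire function of $w^2$, of order $\frac12$. On the circles $|w|=k+\frac14$, its ratio to $\sin(2\pi w)/(2\pi w)$ tends uniformly to $1$. By Rouch\'e's theorem, for large $k$ it has exactly $2k$ zeros with $|w^2|<(k+\frac14)^2$. So the zeros found above are simple and there are no others. Hadamard's theorem gives the product formula.

Finally, $\sum_i\beta_ix^i=M_0^{-1}\prod_{j\ge2}(1-xz^2/z_j^2)^{-1}$. This series has nonnegative coefficients and is bounded at $x=2$. Since $a_iz^{2i}=\beta_0+\dots+\beta_i$ and $\beta_0=1/M_0\ge1$, the last claims follow.
\end{proof}

Since $z$ is a simple zero, it is analytic in $\mu$. Differentiating the formula
\[
u\eta(u)=\int_0^uJ_0\big(2\pi\sqrt{2R+u^2-s^2}\big)\,ds
\]
gives $\partial_u(u\eta)=M_0+u^2\partial_R\eta$. We integrate this equation over $[0,z]$, and we also rewrite it in terms of $1/\eta$. Since $\partial_\mu=a_0\partial_R$, we get
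\begin{equation}\label{ode}
\partial_\mu A=-z,\qquad
\partial_\mu a_i=\sum_{j=1}^{i+1}a_ja_{i+1-j}+(2i+2)\,a_0a_{i+1}.
\end{equation}

\begin{lemma}\label{aper}
Each $a_i$ is a power series in $\mu$ with nonnegative coefficients, convergent for $|\mu|<\mu_c$, and $\partial_\mu a_i\asymp(i+1)a_i$. Moreover, uniformly in $i$,
\[
|a_i(\mu e^{\mathrm i\theta})|\le e^{-c\theta^2}a_i(\mu)\qquad\text{for }\mu\in[\mu_0,\mu_1]\text{ and }|\theta|\le\pi.
\]
\end{lemma}
\begin{proof}
Write $a_{i,p}=[\mu^p]a_i$. Lemma~\ref{zeros} gives $a_{i+1,0}\ge a_{i,0}\ge1$. By \eqref{ode} and induction on $p$, we get $a_{i+1,p}\ge a_{i,p}\ge0$ for all $i$ and $p$. As $a_i$ is analytic on $[0,\mu_c)$, convergence follows from Pringsheim's theorem. The estimate on $\partial_\mu a_i$ follows from \eqref{ode} and $a_i\asymp z^{-2i}$.

The last term of \eqref{ode} gives $(p+1)a_{i,p+1}\ge(i+1)a_{i,p}$. The probability distribution $\pi_p=a_{i,p}\mu^p/a_i(\mu)$ has mean at most $C(i+1)$. So $\pi_{p+1}\ge c\pi_p$ on a set of indices of mass at least $\frac12$, and $\sum_p\min(\pi_p,\pi_{p+1})\ge c$. Thus a fixed fraction of this distribution is a mixture of uniform laws on pairs $\{p,p+1\}$. Its characteristic function therefore has modulus at most $1-c(1-\cos(\theta/2))$.
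\end{proof}

By induction from \eqref{rec}, we have the following structure.
\begin{equation}\label{struct}
\parbox{0.82\textwidth}{Each $[d_1,\dots,d_k]_h$ is a nonnegative linear combination of products of $2h-2+k$ factors $a_i$, whose indices add up to $3h-3+k-|\bd|$.}
\end{equation}

\subsection{Dependence on the boundary lengths}
Put $\sh(L)=\sinh(zL)/(zL)$ and
\[
E_{h,k}=\mathbf 1_{k\ge2}F_{h,k-1}+F_{h-1,k+1}+\sum F_{h_1,k_1}F_{h_2,k_2}.
\]
The sum is over $h_1+h_2=h$ and $k_1+k_2=k+1$, with $k_a\ge1$ and $2h_a-2+k_a\ge1$ for $a=1,2$.

\begin{proposition}\label{vol}
\begin{enumerate}
\item For all $k\ge1$ and $h\ge0$ with $2h-2+k\ge1$,
\[
F_{h,k+1}\asymp(2h-2+k)F_{h,k},\qquad T_{h,k}(\bL)\le F_{h,k}\prod_i\sh(L_i).
\]
\item For $1\le k\le5$ and $h\ge2$,
\[
E_{h,k}\le\frac ChF_{h,k},\qquad T_{h,k}(\bL)\ge\Big(1-\frac{C|\bL|^2}h\Big)F_{h,k}\prod_i\sh(L_i).
\]
\item For $1\le k\le4$ and $h\ge1$,
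\[
\frac{F_{h,k+1}}{F_{h,k}}=\frac{2hz}A+O(1),\qquad F_{h,1}\asymp(2h-2)!\,h^{-1/2}(2A)^{-2h}.
\]
\end{enumerate}
\end{proposition}
\begin{proof}
1. The first estimate follows by differentiating each product in \eqref{struct} and using Lemma~\ref{aper}. For the second, set $\{\bd\}_h=z^{-2|\bd|}[\bd]_h$ and $\widehat S(m)=z^{-2m-2|D|}S(m)$. Then \eqref{rec} gives
\begin{equation}\label{diff}
\{d_1,D\}_h-\{d_1+1,D\}_h=\sum_{i\ge0}\beta_i\,\widehat S(d_1+i)\ge0 .
\end{equation}
By symmetry, $\{\bd\}_h\le\{\mathbf 0\}_h=F_{h,k}$. In the two initial cases this inequality is checked directly. Summing over $\bd$ gives the bound on $T_{h,k}$.

2. By item 1, $F_{h,k}\asymp h^{k-1}F_{h,1}$ for bounded $k$ and $h\ge1$. So \eqref{kdv} gives $F_{h-1,1}\le CF_{h,1}/h^2$. This handles the first two terms of $E_{h,k}$, and item 1 handles the terms of the sum with a factor of genus $0$. It remains to show that
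\[
\sum_{1\le j\le h/2}F_{j,1}F_{h-j,1}\le CF_{h,1}/h .
\]
Integrating $\partial_\mu\log F_{j,1}\le Cj$ and using \eqref{mz}, we get $F_{j,1}\le(Cj)^{2j}$. We also have $F_{h-j,1}\le(C/h)^{2j}F_{h,1}$. For a small fixed $\varepsilon$, the terms with $j\le\varepsilon h$ therefore add up to $O(h^{-2})F_{h,1}$. Each other term is at most $Ch^{-2}F_{j,2}F_{h-j,2}$. By \eqref{kdv}, these add up to at most $Ch^{-2}F_{h,2}\le CF_{h,1}/h$.

Now $\widehat S(m)\le C(1+m+|D|)E_{h,k}$. Since $\beta_i\le C2^{-i}$, repeated use of \eqref{diff} gives
\begin{equation}\label{close}
0\le1-\{\bd\}_h/F_{h,k}\le C|\bd|^2/h .
\end{equation}
The lower bound on $T_{h,k}$ follows, because $\sum_dd^2x^{2d}/(2d+1)!\le x\sinh x$.

3. Insert \eqref{close} in \eqref{dil}. Since $\sum_jM_jz^{2j+2}/(2j+3)!!=A/z$, we get
\[
(2h-2+k)F_{h,k}=\big(A/z+O(1/h)\big)F_{h,k+1}.
\]
This gives the first estimate for large $h$, and item 1 covers bounded $h$. By \eqref{ode}, it says that $\partial_\mu\log(A^{2h}F_{h,k})=O(1)$. We integrate from $\mu=0$, where $A=1/(8\pi^2)$, and use \eqref{mz}.
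\end{proof}

\subsection{Fixing the number of cusps}

\begin{proposition}\label{llt}
The function $\Phi$ is an increasing bijection from $(0,\mu_c)$ to $(0,\infty)$, and $\Phi'>0$. The following estimates hold uniformly over $m\in[\mu_0,\mu_1]$.
\begin{enumerate}
\item If $G$ is a product of series $T_{h_v,k_v}(\bL_v)$ with $\sum_v(2h_v-2+k_v)\ge g$, then $m^p[\mu^p]G\le CG(m)/\sqrt g$ for all $p$.
\item If $G=T_{g,k}(\bL)$ with $1\le k\le4$ and $|\bL|=O(\log g)$, and if $p=g\Phi(m)+O(1)$, then
\[
m^p[\mu^p]G=\frac{1+o(1)}{\sqrt{2\pi g\,m\Phi'(m)}}\,G(m).
\]
\end{enumerate}
\end{proposition}
\begin{proof}
Let $Z$ have law $\PP(Z=p)=m^p[\mu^p]G/G(m)$. By \eqref{struct} and Lemma~\ref{aper},
\begin{equation}\label{char}
|\EE[e^{\mathrm i\theta Z}]|\le e^{-cg\theta^2}\qquad(|\theta|\le\pi).
\end{equation}
Fourier inversion gives item 1.

For item 2, we may assume by compactness that $m$ converges. By Proposition~\ref{vol}, we have $G=(1+o(1))F_{g,k}\prod_i\sh(L_i)$ near $m$, and $\mu\,\partial_\mu\log F_{g,k}=g\Phi+O(1)$. Also $\partial_\mu\log\sh(L_i)=O(\log g)$. Hence, for each fixed real $t$,
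\[
\log\EE\big[e^{tZ/\sqrt g}\big]=g\int_0^{t/\sqrt g}\Phi(me^v)\,dv+o(1)
=t\sqrt g\,\Phi(m)+\frac{t^2}2m\Phi'(m)+o(1).
\]
So $(Z-g\Phi(m))/\sqrt g$ is asymptotically Gaussian with variance $m\Phi'(m)$. By \eqref{char}, this variance is at least $2c$. Item 2 now follows from Fourier inversion and dominated convergence, with \eqref{char} as the domination.

Since $\mu_0$ and $\mu_1$ are arbitrary, $\Phi'>0$ on $(0,\mu_c)$. Clearly $\Phi(0)=0$. By Lemma~\ref{zeros}, $A\le M_0z^3/3$, so $\Phi\ge24\mu/M_0$. This tends to infinity at $\mu_c$.
\end{proof}

In the rest of the paper we fix $\mu_0<\Phi^{-1}(\alpha)<\mu_1$ and set $\mu_*=\Phi^{-1}(n/g)$. Outside a coefficient extraction, functions of $\mu$ are evaluated at $\mu_*$ unless we say otherwise. In particular $\delta=2z$. We will repeatedly use the identity $V_{g,n}=(n-k)!\,[\mu^{n-k}]F_{g,k}$.

\section{Growth of the number of close pairs}\label{seclasso}

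\subsection{First moment estimates}

\begin{proof}[Proof of Proposition~\ref{few}]
Distinguish the cusps $1$ and $2$, and let the others be free. A shortest path from $H_1$ to $H_2$ is a simple arc. The boundary of a neighbourhood of this arc and of the two horoballs cuts off a pair of pants from $\overline X$. Its tight length is at most $2d(H_1,H_2)+2$. By \eqref{integ} and Propositions~\ref{llt} and~\ref{vol}, the probability in question is at most
\[
\int_0^{2s+2}\frac{[\mu^{n-2}]\,T_{0,3}T_{g,1}(x)}{[\mu^{n-2}]F_{g,2}}\,x\,dx
\le C\frac{F_{g,1}}{F_{g,2}}\int_0^{2s+2}e^{zx}\,dx\le\frac{Ce^{\delta s}}g.\qedhere
\]
\end{proof}

We turn to Theorem~\ref{many}, and fix $r$ as in its statement.

\begin{definition}
An $\{i,j\}$-\emph{lasso} is a simple closed geodesic $\gamma$ of length in $[2r-1,2r]$ with two properties. It cuts $X$ into a pair of pants $P$ with cusps $i,j$ and a surface $Q$. It is a tight boundary of $Q$, when all $n-2$ cusps of $Q$ are free. The lasso is
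\begin{itemize}
\item \emph{minimal} if $d(H_i,H_j)=d_P(H_i,H_j)$;
\item \emph{sparse} if $K_s(\gamma):=\#\{k:d(H_k,\gamma)\le s\}\le r^3e^{\delta s}$ for all integers $0\le s\le r+3$.
\end{itemize}
\end{definition}

\begin{lemma}\label{moments}
The expected number $\Lambda$ of lassos satisfies $\Lambda\asymp ge^{\delta r}$. The expected number of ordered pairs of disjoint lassos is at most $(1+o(1))\Lambda^2$.
\end{lemma}
\begin{proof}
Since the cusps are labelled, the symmetry factors in Mirzakhani's formula are equal to $1$ here. By Propositions~\ref{vol} and~\ref{llt}, the intensity of $\{1,2\}$-lassos of length $\ell$ is
\[
\ell\,\frac{[\mu^{n-2}]T_{g,1}(\ell)}{[\mu^{n-2}]F_{g,2}}=(1+o(1))\,\varphi(\ell),\qquad\varphi(\ell)=\frac{A\sinh(z\ell)}{2gz^2}.
\]
Integrating over $\ell$ and multiplying by $\binom n2$ gives the first claim.

Two disjoint lassos bound disjoint pairs of pants, so they involve four distinct cusps. The complement of these pairs of pants has two tight boundaries. Indeed, once its cusps are filled in, it is contained in the surface $\overline Q$ of either lasso. For two given pairs of cusps, the intensity of such pairs of lassos is therefore at most
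\[
\ell\ell'\,\frac{[\mu^{n-4}]T_{g,2}(\ell,\ell')}{[\mu^{n-4}]F_{g,4}}=(1+o(1))\,\varphi(\ell)\varphi(\ell').\qedhere
\]
\end{proof}

Let $\PP_\ell$ be the law of a surface with a marked $\{1,2\}$-lasso $\gamma$ of length $\ell$. By Mirzakhani's formula, $Q$ follows the normalized Weil--Petersson measure on $\Mt_{g,1,n-2}(\ell)$. Given $Q$, the point $t_1$ of Lemma~\ref{pants} is uniform on $\partial Q$.

\begin{lemma}\label{sparse}
We have $\PP_\ell(\gamma\text{ is not sparse})\le C/r$.
\end{lemma}
\begin{proof}
Suppose that $d(H_k,\gamma)\le s$ for some $k\ge3$, and distinguish the cusp $k$ in $Q$. The boundary $\gamma$ remains tight. A neighbourhood of $\gamma$, of $H_k$ and of a shortest path between them is a pair of pants. Its third boundary has tight length at most $\ell+2s+1$. We sum \eqref{integ} over the $n-2$ choices of $k$ and use Propositions~\ref{vol} and~\ref{llt}:
\[
\EE_\ell[K_s(\gamma)]\le2+\int_0^{\ell+2s+1}\frac{[\mu^{n-3}]\,T_{0,3}T_{g,1}(x)}{[\mu^{n-2}]T_{g,1}(\ell)}\,x\,dx\le C\ell e^{\delta s}.
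\]
Markov's inequality and a union bound over $s$ conclude the proof.
\end{proof}

\subsection{Most lassos are minimal}

\begin{proposition}\label{minimal}
We have $\PP_\ell(\gamma\text{ is not minimal})\le Ce^{\delta r}/g$.
\end{proposition}

We first set up the count of possible shortcuts. Call an arc of $\overline Q$ with endpoints on $\gamma$ \emph{essential} if it is not homotopic in $\overline Q$, with fixed endpoints, to a path in $\gamma$. Let $\mathcal B$ be the set of isotopy classes of oriented essential simple arcs, where the endpoints may slide along $\gamma$.

A neighbourhood of $\gamma$ and of an arc in a class $b\in\mathcal B$ is a pair of pants in $\overline Q$. Its two other boundaries are not contractible. Since $g\ge2$, they are homotopic neither to $\gamma$ nor to each other. They determine $b$ up to orientation. Let $\ell_1(b),\ell_2(b)$ be their tight lengths. The complement of the pair of pants is either connected of genus $g-1$, or has two components with genera adding up to $g$. Hence \eqref{integ} bounds $\EE_\ell\sum_bf(\ell_1(b),\ell_2(b))$ by
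\[
C\iint f(x_1,x_2)\,\frac{[\mu^{n-2}]\,T_{0,3}\big(T_{g-1,2}(x_1,x_2)+\sum_{h=1}^{g-1}T_{h,1}(x_1)T_{g-h,1}(x_2)\big)}{[\mu^{n-2}]T_{g,1}(\ell)}\,x_1x_2\,dx_1dx_2 .
\]
By Propositions~\ref{llt} and~\ref{vol}, and in particular $E_{g,1}\le CF_{g,1}/g$, we obtain for $f\ge0$
\begin{equation}\label{arcs}
\EE_\ell\sum_{b\in\mathcal B}f(\ell_1(b),\ell_2(b))\le\frac{C\ell e^{-z\ell}}g\iint f(x_1,x_2)\,e^{z(x_1+x_2)}\,dx_1dx_2 .
\end{equation}
A direct use of this bound would lose a factor $\ell$ in Proposition~\ref{minimal}. We recover this factor from the randomness of $t_1$.

Parametrize $\gamma$ by arclength, with its orientation as the boundary of $Q$. Fix $b\in\mathcal B$. A lift of a representative of $b$ to the universal cover of $\overline Q$ joins two distinct boundary lines $\gamma^+$ and $\gamma^-$. Lift the parametrization to these lines in such a way that the arc goes from $\gamma^+(x)$ to $\gamma^-(y)$ with
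\begin{equation}\label{window}
0<y-x<\ell .
\end{equation}
The endpoints of an arc never meet during an isotopy. So every arc in the class $b$ has a lift from $\gamma^+$ to $\gamma^-$ that satisfies \eqref{window}. For arbitrary $x,y\in\mathbb R$, let $D(x,y)$ be the infimum of the lengths of paths from $\gamma^+(x)$ to $\gamma^-(y)$. Set
\[
I_b=\{x\in\mathbb R:D(x,x+\ell/2)\le\ell/2+1\}.
\]

\begin{lemma}\label{cross}
If $I_b\ne\emptyset$, then $\ell_1(b),\ell_2(b)\le\ell+1$, and $I_b$ has diameter at most $3+\ell-\frac12(\ell_1(b)+\ell_2(b))$.
\end{lemma}
\begin{proof}
Continue a path from $\gamma^+(x)$ to $\gamma^-(y)$ along $\gamma^-$, up to $\gamma^-(x)$ or up to $\gamma^-(x+\ell)$. The two resulting paths project to closed curves homotopic to the two other boundaries of the pair of pants. With a suitable numbering,
\begin{equation}\label{closing}
\ell_1\le D(x,y)+|y-x|,\qquad\ell_2\le D(x,y)+|y-x-\ell|.
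\end{equation}
The first claim follows by taking $x\in I_b$ and $y=x+\ell/2$.

Suppose that $x$ and $x+\Delta$ belong to $I_b$, with $\Delta>0$. The points
\[
p_1=\gamma^+(x),\quad p_2=\gamma^+(x+\Delta),\quad p_3=\gamma^-(x+\ell/2),\quad p_4=\gamma^-(x+\Delta+\ell/2)
\]
appear in this cyclic order on the boundary of a simply connected surface. So every path from $p_1$ to $p_3$ meets every path from $p_2$ to $p_4$. Take two almost optimal paths and reconnect them at a common point. Joining $p_1$ to $p_2$ and $p_3$ to $p_4$ gives $2\Delta\le\ell+2$, by Lemma~\ref{morse}. Joining $p_2$ to $p_3$ and $p_1$ to $p_4$ gives
\[
D(x+\Delta,x+\ell/2)+D(x,x+\Delta+\ell/2)\le\ell+2 .
\]
By \eqref{closing}, we conclude that $\ell_1+\ell_2\le\ell+2+|\ell-2\Delta|\le2\ell+6-2\Delta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{minimal}]
Let $\mathcal E$ be the event that $Q$ contains an essential simple arc of length at most $\ell/4+1$. The class of such an arc satisfies $\ell_1+\ell_2\le3\ell/2+2$. By \eqref{arcs},
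\[
\PP_\ell(\mathcal E)\le C\ell^2e^{z\ell/2}/g\le Ce^{z\ell}/g .
\]

Suppose that $\mathcal E$ fails and that $\gamma$ is not minimal. A shortest path $\omega$ from $H_1$ to $H_2$ in $X$ is a simple geodesic arc, and $\ell(\omega)<d_P(H_1,H_2)\le\ell/2+1$. It meets $Q$ in finitely many arcs. By Lemma~\ref{morse}, each inessential one can be replaced by a path in $\gamma$ that is no longer. So at least one of these arcs is essential. Since $\mathcal E$ fails, exactly one is. Call it $\beta$, let $b$ be its class, and let $u,v$ be its endpoints. After the replacements, the rest of $\omega$ lies in $P$. Lemma~\ref{pants} then gives
\[
d_\gamma(t_1,u)+\ell(\beta)+d_\gamma(v,t_2)\le\ell/2+1 .
\]
Lift $\beta$ to an arc from $\gamma^+(x)$ to $\gamma^-(y)$ satisfying \eqref{window}. Let $x'$ be a parameter of $t_1$ closest to $x$, and $y'$ a parameter of $t_2$ closest to $y$. Then $D(x',y')\le\ell/2+1$. As $\ell(\beta)>\ell/4+1$, we also have $|x-x'|+|y-y'|<\ell/4$. Since $y'-x'\in\ell/2+\ell\mathbb Z$, condition \eqref{window} forces $y'-x'=\ell/2$. Thus $x'\in I_b$.

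We have shown that $t_1$ lies in the projection of $I_b$ for some $b$. These sets depend only on $Q$, and $t_1$ is uniform on a circle of length $\ell$. By Lemma~\ref{cross} and \eqref{arcs}, this event has probability at most
\[
\frac1\ell\cdot\frac{C\ell e^{-z\ell}}g\int_0^{\ell+1}\!\!\int_0^{\ell+1}\Big(3+\ell-\frac{x_1+x_2}2\Big)e^{z(x_1+x_2)}\,dx_1dx_2\le\frac{Ce^{z\ell}}g .
\]
It remains to note that $z\ell\le\delta r$.
\end{proof}

\subsection{Second moment bound}

\begin{proof}[Proof of Theorem~\ref{many}]
Call a lasso \emph{good} if it is minimal and sparse, and let $N$ be the number of good lassos. Join $i$ and $j$ when there is a good $\{i,j\}$-lasso. By Lemma~\ref{pants}, two minimal $\{i,j\}$-lassos have the same length, so almost surely they coincide. The graph therefore has $N$ edges, and each edge satisfies $d(H_i,H_j)\le r+1$. If $\gamma$ is a good $\{i,j\}$-lasso, then any path from $H_i$ to a horoball other than $H_i,H_j$ crosses $\gamma$. So the degree of $i$ is at most $K_{r+1}(\gamma)\le Cr^3e^{\delta r}$.

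By Lemma~\ref{sparse} and Proposition~\ref{minimal},
\[
\EE[N]\ge\big(1-Ce^{\delta r}/g-o(1)\big)\Lambda .
\]
Let $\gamma$ be good, and let $\gamma'$ be a good $\{i',j'\}$-lasso that shares a point $u$ with $\gamma$. Lemma~\ref{pants} applied to $\gamma'$ gives $d(H_{i'},u)+d(u,H_{j'})\le r+2$. The number of such lassos $\gamma'$, including $\gamma$ itself, is thus at most
\[
\sum_{s=0}^{r+2}K_s(\gamma)K_{r+3-s}(\gamma)\le Cr^7e^{\delta r}.
\]
This is $o(\Lambda)$, because $r=O(\log g)$. With Lemma~\ref{moments}, we get $\EE[N^2]\le(1+o(1))\Lambda^2$. Hence
\[
\PP(N<\Lambda/2)\le\frac{4\,\EE[(N-\Lambda)^2]}{\Lambda^2}\le\frac{Ce^{\delta r}}g+o(1).\qedhere
\]
\end{proof}

\section{Isoperimetric inequalities}\label{seciso}
It remains to prove Proposition~\ref{conc}. As in \cite{Mir13,BCL}, we use a first moment bound on separating multicurves. We keep track of the number of components and of the short geodesics, because small sets may expand badly.

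\subsection{Geodesic subsurfaces}
A \emph{subsurface} is a closed subset $Y\notin\{\emptyset,X\}$ bounded by disjoint simple closed geodesics, each of which has $Y$ on exactly one side. Let $j(Y)$ be its number of components and $m(Y)=|Y|/(2\pi)$. Let $w(Y)$ be the sum of $\log(1/\ell(\gamma))$ over the simple closed geodesics $\gamma\subset Y$ of length less than $1$. We write $w^\circ(Y)$ for the same sum without the boundary curves.

\begin{lemma}\label{short}
Let $\lambda\in[0,1]$. In any moduli space of surfaces of area $2\pi m$, the mean of $e^{\lambda w^\circ}$ is at most $3^{3\lambda m/2}$.
\end{lemma}
\begin{proof}
By Jensen's inequality we may take $\lambda=1$. The interior simple closed geodesics shorter than $1$ are disjoint, and there are at most $3m/2$ of them. We have $e^{w^\circ}\le\sum_\Gamma\prod_{\gamma\in\Gamma}\ell(\gamma)^{-1}$, where $\Gamma$ runs over all sets of such geodesics. Apply Mirzakhani's formula to each type of $\Gamma$. Volumes are polynomials with nonnegative coefficients, and $\int_0^1x^a\,dx\le2\int_0^1x^{a+1}\,dx$ for $a\ge0$. So the mean of this sum is at most the mean of $\sum_\Gamma2^{\#\Gamma}\le3^{3m/2}$.
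\end{proof}

\begin{proposition}\label{iso}
With high probability, for every subsurface $Y$ with $m(Y)\le3\chi/4$ and every $\kappa\ge0$,
\[
m(Y)+w(Y)\le C\big(\ell(\partial Y)+\kappa j(Y)+\chi e^{-\kappa}\big).
\]
\end{proposition}
\begin{proof}
Let $Y'$ be the closure of $X\setminus Y$, and let $k$ be the number of boundary curves. Write $j,h,p,m$ for the number of components, total genus, number of cusps and normalized area of $Y$. Use primes for $Y'$. For a component $v$ of either side, with genus $h_v$ and $k_v$ boundary curves, put $\nu_v=2h_v+k_v-1$. Let $\nu$ and $\nu'$ be the sums of the $\nu_v$ on the two sides. Set $b=k-j-j'+1\ge0$, $q=2h+b$ and $q'=2h'+b$. Then $g=h+h'+b$, and
\[
q+q'=2g,\qquad\nu=q+j'-1,\qquad\nu'=q'+j-1,\qquad\nu-k\le m\le q+k+p .
\]
The index $0$ will refer to the side with the smaller value of $q$. Since $m\le3\chi/4$, we have $m_0\ge m/3$.

\emph{Step 1: volumes.} Propositions~\ref{vol} and~\ref{llt} give
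\[
F_{h_v,k_v}\le C^{k_v}\nu_v!\,(2A)^{-2h_v}\quad\text{on }[0,\mu_1],\qquad
\frac{\mu_*^nV_{g,n}}{n!}\ge cg^{-4}(2g)!\,(2A)^{-2g}.
\]
Label the $k$ curves. Fix the two partitions of these labels into components, and the genera of the components. For small $\tau>0$ and large $M$, we bound the expected sum, over the corresponding subsurfaces, of the weight
\[
\Theta(Y)=e^{\tau m_0}\prod_{\gamma\subset\partial Y}\max\big(1,1/\ell(\gamma)\big)\,e^{-M\ell(\gamma)} .
\]
Proposition~\ref{vol} at $\mu=0$ gives $V_{h,k}(\bL)\le V_{h,k}e^{|\bL|/2}$. So in Mirzakhani's formula, the integral over each length contributes at most $C/M$. The sum over the distributions of the cusps, with weight $e^{\tau p_0}$, is at most $n!\,\mu_*^{-n}\prod_vF_{h_v,k_v}$. In this product, the factors of side $0$ are evaluated at $\mu_*e^\tau$ and the others at $\mu_*$. We have $A(\mu_*)/A(\mu_*e^\tau)\le e^{C\tau}$, $2A\le1$ and $m_0\le q_0+k+p_0$. The expected sum is therefore at most
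\[
Cg^4\,(C/M)^k\,e^{C\tau q_0}\,\frac{\prod_v\nu_v!}{(2g)!}.
\]
We fix $\tau$ small enough that $e^{C\tau}\le2$ and $\mu_*e^\tau\le\mu_1$.

\emph{Step 2: summing over types.} Fix $k,j,j',h$. On the side of $Y$, Vandermonde's identity gives
\[
\prod_v\nu_v!\le\binom\nu{2h}\prod_v(2h_v)!\prod_v(k_v-1)!\,.
\]
The sum of $\prod(2h_v)!$ over the genera is at most $3^j(2h)!$, because $\sum_{a=0}^Na!(N-a)!\le3\,N!$. The sum of $\prod(k_v-1)!$ over the partitions is the number of permutations of $k$ elements with $j$ cycles. This is at most $2^kk!/j!\le4^k(k-j)!$. As $\nu=2h+k-j$, the side of $Y$ contributes at most $12^k\nu!$. The same bound holds for $Y'$, with $\nu'$ in place of $\nu$.

We divide by $k!$ to forget the labels. Since $(j-1)!(j'-1)!\le k!$ and $\binom{2g}q\ge2^{q_0}$,
\[
\frac{\nu!\,\nu'!}{k!\,(2g)!}\le2^{-q_0}\binom\nu{j'-1}\binom{\nu'}{j-1}.
\]
Let $\sigma=\tau/6$. The first binomial coefficient is at most $e^{\sigma\nu}\sigma^{-k}$. The second is at most $(2e\chi/j)^j$, because $\nu'\le2\chi$ and $j\le\chi$. Moreover $\sigma m\le\tau m_0-\sigma(\nu-k)$. Finally, choose $\lambda\in(0,1]$ with $3^{3\lambda/2}\le e^{\sigma/2}$, and apply Lemma~\ref{short} to each component of $Y$. We obtain
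\[
\EE\sum_Y\exp\Big(\frac\sigma2m(Y)+\lambda w(Y)-M\ell(\partial Y)-j\log\frac{e\chi}j\Big)\le Cg^4\sum_{k,j,j',h}(C/M)^k\le Cg^5,
\]
provided $M$ is a large enough constant.

By Markov's inequality, with high probability every term on the left is at most $g^6$. We conclude with the inequalities $\log(g)\le j\log(e\chi/j)\le\kappa j+\chi e^{-\kappa}$, valid for $1\le j\le\chi$.
\end{proof}

\subsection{Growth of neighbourhoods}
Call a connected subset of $X$ \emph{elementary} if the image of its fundamental group in $\pi_1(X)$ is trivial or cyclic. The following straightening argument is standard.

\begin{lemma}\label{straight}
Let $\Omega\subset X$ be a compact domain with $j$ components, bounded by disjoint piecewise smooth simple curves. There is a set $Y$, which is a subsurface or $\emptyset$ or $X$, such that
\[
j(Y)\le j,\qquad\ell(\partial Y)\le\ell(\partial\Omega),\qquad\big||Y|-|\Omega|\big|\le\ell(\partial\Omega).
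\]
It contains every closed geodesic homotopic into a non-elementary component of $\Omega$, and it is empty if all components are elementary.
\end{lemma}
\begin{proof}
On the quotient of the hyperbolic plane by a trivial or infinite cyclic group, the area form has a primitive of norm at most $1$. In the trivial and parabolic cases it is $dx/y$. In the hyperbolic case it is $\sinh(\varrho)\,dt$ in Fermi coordinates, and it vanishes along the closed geodesic. By Stokes' formula, an elementary domain has area at most its perimeter. For the same reason, an isotopy from a simple curve to its geodesic sweeps a signed area at most the length of the curve.

Discard the elementary components. In the others, fill in the discs and once-punctured discs bounded by boundary curves. The resulting domains are disjoint, and their interiors are isotopic to disjoint regions bounded by the geodesic representatives of the remaining curves. Let $Y$ be the closure of the union of these regions. Each boundary curve of $\Omega$ is involved in just one of the three operations, and accounts for a change of area at most its length.
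\end{proof}

\begin{proof}[Proof of Proposition~\ref{conc}]
We work on the event of Proposition~\ref{iso}. First let $U_0$ be a finite nonempty set of thick points, and put $a(s)=|B(U_0,s)|$. The function $a$ is absolutely continuous. For almost every $s$, Lemma~\ref{straight} applies to the closure $\Omega$ of $B(U_0,s)$, and $\ell(\partial\Omega)=a'(s)$. We claim that for almost every $s\ge2$ with $a(s)\le|X|/2$,
\begin{equation}\label{diffineq}
a(s)\le C_1a'(s)+C_1\chi e^{-s/C_1}.
\end{equation}
We may assume that $a'(s)\le a(s)/2$. Then the set $Y$ of Lemma~\ref{straight} has area at most $3|X|/4$.

In each of the $j$ components of $\Omega$, choose a point $x\in U_0$. If the component is elementary, then Lemma~\ref{straight} shows that for almost every $s'\le s$ the ball $B(x,s')$ has area at most its perimeter. So $|B(x,s)|\ge e^{s-1}|B(x,1)|\ge cs$.

Suppose now that the component is not elementary. Thick points make up more than half of $X$, so one of them lies outside $\Omega$. Follow a shortest path from $x$ to this point for time $s-1$. The time spent in the thick part is at most $C|B(x,s)|$, by the bound on the injectivity radius. Since thin regions are at distance at least $1$ from each other, the number of thin regions visited is also at most $C|B(x,s)|$. Being a shortest path between thick points, the path spends time at most $1$ in a horoball, and at most $1+2\log(2/\ell(\gamma))$ in the collar of $\gamma$. If it enters this collar, then $B(x,s)$ contains one of the two boundary curves of the collar. In that case $\gamma\subset Y$, and a given $\gamma$ arises in this way for at most two components.

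Summing over all components, we get $js\le C(a(s)+w(Y))$. We also have $a(s)\le|Y|+a'(s)$. Proposition~\ref{iso} now gives, for every $\kappa\ge0$,
\[
a(s)+js\le C_1\big(a'(s)+\kappa j+\chi e^{-\kappa}\big).
\]
Taking $\kappa=s/C_1$ proves \eqref{diffineq}.

Now let $|U|\ge t|X|$ and $s_0=\log(2/t)$. By Section~\ref{secdef}, at least half of $U$ lies within distance $s_0$ of the thick part. Let $U_0$ be a maximal $1$-separated set of thick points in $B(U,s_0)$. The balls of radius $s_0+1$ around $U_0$ cover half of $U$, and each has area at most $C/t$. Hence $\#U_0\ge ct^2\chi$ and $a(1)\ge ct^2\chi$. For $s\ge C\log(2/t)$, inequality \eqref{diffineq} then gives $a'(s)\ge a(s)/(2C_1)$, as long as $a(s)\le|X|/2$. It follows that $|B(U,s_t/2)|>|X|/2$ if $C_0$ is large enough.

If $V=X\setminus B(U,s_t)$ had area at least $t|X|$, the same bound would hold for $V$. This is impossible, because $B(U,s_t/2)$ and $B(V,s_t/2)$ are disjoint.
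\end{proof}

\end{document}
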